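\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\kb{{\overline k}}
\def\cQ{{\mathcal Q}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}

\begin{document}

\title[Strong approximation and pairs of quadratic forms]
{Strong approximation and representation by pairs of integral quadratic forms in bounded codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Man muss immer generalisieren.} \hfill Attributed to C.~G.~J.~Jacobi

\section*{Introduction}

By a theorem of Eichler and Kneser, an indefinite integral quadratic form of rank $m$ represents every nondegenerate form of rank $n\le m-3$ which it represents locally. Colliot-Th\'el\`ene and Xu \cite{CTX} showed that, for $m\geq 3$, the Brauer--Manin obstruction accounts for all failures in smaller codimension. A striking feature of these results is that only the codimension $m-n$ matters. The reason is that the representations form a homogeneous space of a spin group.

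This paper proves a theorem of the same shape for the simultaneous representation of two quadratic forms by two others, that is, for the system
$${}^tLAL=B,\qquad {}^tLA'L=B'$$
in an unknown $m\times n$ matrix $L$. We assume that the system is nonsingular, in the sense that $\det(xA+yA')\det(xB+yB')$ has no repeated factor. The pair $(A,A')$ then has only finitely many automorphisms.

The main result, Theorem \ref{main}, says that {\it for $m\ge n+9$, over any number field, the variety of solutions satisfies strong approximation as soon as it has a rational point.} The place left out of the approximation may be any place at which the set of solutions is not compact. Over $\Z$ this means the following. If the real solutions are unbounded, and if there is a rational solution and a solution in every $\Z_p$, then there is a solution in integers, and such solutions are Zariski dense.

That a bounded codimension should suffice is not what a count of equations suggests. There are $n(n+1)$ quadratic equations in $mn$ unknowns. The usual heuristic predicts $H^{n(m-2n-2)}$ solutions in a box of side $H$, and the exponent is negative for $m<2n+2$. Choosing the columns of $L$ one after another also breaks down near $m=2n$, since the last column must satisfy $2(n-1)$ linear conditions.

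What replaces the group is a supply of reflections which depend on the solution. If a vector $w$ is isotropic and orthogonal to the image of $L$ for one form of the pencil, then the reflection in $w$ with respect to {\it another} form of the pencil takes $L$ to a new solution. This is an analogue, over the line which parametrizes the pencil, of Kneser's passage to a neighbouring lattice.

In \S\ref{field} we study these neighbours over an arbitrary field, and in \S\ref{local} over local fields. In \S\ref{rational} we use them to produce rational solutions with mild denominators. In \S\ref{aux} we deduce from the results of \cite{CTX} on affine quadrics an approximation theorem for the vectors $w$. In \S\ref{integers} one last reflection removes all the denominators at once. Earlier work is discussed in \S\ref{earlier}.

Two things are not achieved. The geometry suggests that the right bound is $m\ge n+4$, and we do not treat the codimensions $4$ to $8$. Also, the existence of a rational solution, which for one form is given by Hasse's theorem, remains a hypothesis, except in the cases of Corollary \ref{imaginary}.

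\section{Notation; strong approximation for affine quadrics}\label{notation}

All fields have characteristic different from $2$. One letter $f$ denotes a quadratic form, the symmetric bilinear form with $f(x,x)=f(x)$, and the linear map $x\mapsto fx=f(x,\cdot)$ to the dual space. The discriminant of a form is its determinant.

For a number field $k$ with ring of integers $O$, we write $k_v$, $O_v$, $\kappa_v$ for the completion at a place $v$, its ring of integers and its residue field, and $O_S$ for the ring of $S$-integers. A $k$-variety $X$ satisfies {\it strong approximation off $v_0$} if $X(k)$ is dense in the space of adelic points of $X$ without $v_0$-component.

Two consequences of the implicit function theorem are used without comment. A smooth morphism is open on $k_v$-points. On a smooth geometrically integral variety, a nonempty open set of $k_v$-points is Zariski dense. We use the Hasse--Minkowski theorem in the form: the Witt index over $k$ is the least of the Witt indices over the $k_v$.

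We shall need three further results. In the first, $\theta$ is the spinor norm and $(\ ,\ )_v=\pm1$ is the Hilbert symbol.

\begin{thm}[{\cite[Theorem 3.7 and \S5.6]{CTX}}]\label{ctx}
Let $\delta$ be a nondegenerate ternary form over a number field $k$, isotropic over $k_{v_0}$, and let $d=-{\rm disc}(\delta)$. Let $Z$ be the quadric $\delta=1$, and let $w_0\in Z(k)$. If $(\gamma_v)$ is an adelic point of $SO(\delta)$ such that $\prod_v(d,\theta(\gamma_v))_v=1$, then $(\gamma_vw_0)_{v\ne v_0}$ lies in the adelic closure of $Z(k)$.
\end{thm}

\begin{thm}[{\cite[Theorem 10.1]{CTSSD}}]\label{ctssd}
Over a number field, the smooth locus of a geometrically integral, nonconical complete intersection of two quadrics in $\P^N$, $N\ge8$, satisfies the Hasse principle and weak approximation.
\end{thm}

\begin{thm}[Lang--Weil \cite{LW}]\label{lw}
Let ${\bf Z}\to{\bf B}$ be a morphism of schemes of finite type over $\Z$. For every sufficiently large finite field $\kappa$, every geometrically irreducible fibre above a point of ${\bf B}(\kappa)$ has a $\kappa$-point.
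\end{thm}

\section{Representation of a pair by a pair over a field}\label{field}

\subsection{}\label{setup}
Let $k$ be a field with algebraic closure $\kb$. Let $f,f'$ be quadratic forms on $M=k^m$ and let $g,g'$ be quadratic forms on $V=k^n$, $n\geq1$. We put $c=m-n$. Until \S\ref{earlier} we assume $c\ge9$. Let $X$ be the $k$-variety of linear maps $L:V\to M$ such that
$$f\circ L=g,\qquad f'\circ L=g'.$$
On $E=V\oplus M$ consider $Q=(-g)\perp f$ and $Q'=(-g')\perp f'$. For a scalar $t$ we write $f_t=f+tf'$, and for a vector $\tau=(\tau_0,\tau_1)$ we write $f_\tau=\tau_0f+\tau_1f'$. The same notation is used for $g$ and $Q$. We always assume:

\smallskip
(N) {\it The binary form $\det(f_\tau)\det(g_\tau)$ is nonzero and has no repeated factor over $\kb$.}
\smallskip

We also assume that $Q'$ is nondegenerate. Over an infinite field this is achieved by changing the basis of the pencil, which does not change $X$. Let $\Delta(t)=\det Q_t$. Over $\kb$ there is a basis $(e_i)$ of $E$, consisting of vectors of $V$ and of $M$, in which
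\begin{equation}\label{diag}
Q_t=\sum_i(t-a_i)x_i^2,\qquad a_i\ne a_j\ \text{ for } i\ne j.
\end{equation}

Let $F$ be the scheme of $n$-dimensional subspaces $\Pi\subset E$ on which $Q$ and $Q'$ vanish. It is smooth, projective and geometrically integral (\cite{Reid}; see \cite[Lemma 2.1]{JS}). Put
$$\rho(\Pi)=\dim(\Pi\cap M).$$
Sending a map to its graph identifies $X$ with the open subset $\rho=0$ of $F$. It follows from Lemma \ref{lower} below that this subset is not empty.

We write $\Pi^{\perp t}$ for the orthogonal of $\Pi$ with respect to $Q_t$.

\begin{lem}\label{basic}
Let $\Pi\in F(\kb)$.

{\rm(i)} For each $\tau\ne0$ the map $Q_\tau:E\to E^*$ is injective on $\Pi$.

{\rm(ii)} A nonzero linear form $\xi$ on $E$ vanishes on $\Pi^{\perp t}$ for only finitely many $t$.
\end{lem}

\begin{proof}
As $Q'(e_i)=1$, no $e_i$ lies in $\Pi$. This gives (i). If $\xi$ vanishes on $\Pi^{\perp t}$ and $\Delta(t)\neq0$, then $Q_t^{-1}\xi=\sum_i\xi(e_i)(t-a_i)^{-1}e_i$ lies in $\Pi$. If this holds for infinitely many $t$, it holds identically in $t$. Taking residues we get $\xi(e_i)e_i\in\Pi$ for all $i$, so that $\xi=0$.
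\end{proof}

The form $Q_t$ induces a form on the $c$-dimensional space
$$R_t(\Pi)=\Pi^{\perp t}/\Pi .$$
If $\Delta(t)\ne0$, this form is nondegenerate, and its Witt index is that of $Q_t$ minus $n$. When $\Pi$ is the graph of $L$, each class modulo $\Pi$ has a unique representative in $M$. For $\tau\neq0$ put
$$R_\tau(L)=\{w\in M:\ f_\tau(w,LV)=0\}.$$
Then $R_t(\Pi)$ is identified with $R_t(L):=R_{(1,t)}(L)$, equipped with $f_t$. For every $\tau\ne0$,
\begin{equation}\label{rankq}
f_\tau L:V\to M^*\ \text{is injective},\qquad {\rm rank}\,(f_\tau|R_\tau(L))\ge c-1 .
\end{equation}
Indeed $f_\tau Lx=0$ implies $g_\tau x=0$, hence $x=0$ by Lemma \ref{basic}(i). The radical of $Q_\tau$ on the orthogonal of $\Pi$ is $\Pi+\ker Q_\tau$, which gives the second assertion. In particular the spaces $R_\tau(L)$ form a vector bundle of rank $c$ on $X\times(\A^2\setminus0)$.

\subsection{}\label{neighbours}
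Let $\Pi\in F(k)$. Let $\cQ_\Pi$ be the variety of pairs $(t,[w])$, where $\Delta(t)\ne0$ and $[w]$ is an isotropic line in $R_t(\Pi)$. It is a family of smooth quadrics over an open subset of the line, so it is smooth and geometrically integral. The $\cQ_\Pi$ are the fibres of a smooth morphism to $F$.

For such a pair let $\varphi_w$ be the linear form $Q'(w,\cdot)$ on $\Pi$. Suppose $\varphi_w\ne0$. The lifts $\tilde w\in E$ of $w$ with $Q'(\tilde w)=0$ form a coset of $\ker\varphi_w$. Hence
$$\Pi_w=\ker\varphi_w\oplus k\tilde w$$
is a well defined point of $F$, which depends algebraically on $(\Pi,t,[w])$. We call it a {\it neighbour of $\Pi$ at $t$}. The relation is symmetric: any $\pi\in\Pi\setminus\ker\varphi_w$ defines an isotropic vector of $R_t(\Pi_w)$, and $(\Pi_w)_\pi=\Pi$.

Suppose that $\Pi$ is the graph of $L$, and let $w\in R_t(L)$ satisfy $f_t(w)=0$. If $f'(w)\ne0$, put
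\begin{equation}\label{reflect}
L_w(x)=Lx-2\,\frac{f'(w,Lx)}{f'(w)}\,w .
\end{equation}
Then $f'\circ L_w=g'$, since we have applied a reflection of $f'$. Also $f_t\circ L_w=g_t$, since $w$ is isotropic and orthogonal to $LV$ for $f_t$. Thus $L_w\in X$. When $\varphi_w\ne0$ there are two cases. If $f'(w)\neq0$, then $\Pi_w$ is the graph of $L_w$. If $f'(w)=0$, then $w\in\Pi_w\cap M$, and $\Pi_w\notin X$.

\begin{lem}\label{lower}
For every $\Pi\in F(k)$, the open subset $\cQ_\Pi^\circ\subset\cQ_\Pi$ defined by
$$\varphi_w\ne0,\qquad\rho(\Pi_w)\le\max(\rho(\Pi)-1,0)$$
is not empty.
\end{lem}

\begin{proof}
We may assume $k=\kb$. Suppose $\rho(\Pi)\ge1$. Choose $x\ne0$ in $\Pi\cap M$, and a linear form $\lambda\ne0$ on $E$ which vanishes on $\Pi+M$. By Lemma \ref{basic}(ii), for general $t$ both $Q'x$ and $\lambda$ induce nonzero linear forms on $R_t(\Pi)$. A general isotropic $w$ therefore has $\varphi_w(x)\ne0$ and $\lambda(w)\ne0$. The second condition gives $\Pi_w\cap M=\ker\varphi_w\cap M$. By the first, this space has dimension $\rho(\Pi)-1$.

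Suppose now that $\Pi$ is the graph of $L$. Again $\varphi_w\ne0$ for general $(t,[w])$, by Lemma \ref{basic}(ii). If $f'(w)$ vanished on all of $\cQ_\Pi$, the restrictions of $f'$ and $f_t$ to $R_t(L)$ would be linearly dependent for almost all $t$, hence for all $t$. Take $t=a_i$ with $e_i\in M$. Then $e_i\in R_t(L)$, $f_t(e_i)=0$ and $f'(e_i)=1$, whereas $f_t$ is not zero on $R_t(L)$ by \eqref{rankq}. This is a contradiction.
\end{proof}

Since $\Pi$ and $\Pi_w$ have a hyperplane in common, the inequality in the lemma is in fact an equality.

\subsection{}
The space $R_\tau(L)$ has codimension $n$ in $M$. When $n$ is large compared with $c$, linear algebra alone gives no lower bound for the rank of the other members of the pencil on this space. The following proposition supplies one.

\begin{prop}\label{rank}
Assume ${\rm char}(k)=0$. There is a dense open subset $X^\circ\subset X$ such that, for all $L\in X^\circ(\kb)$ and all linearly independent $\sigma,\tau\in\kb^2$, the restriction of $f_\sigma$ to $R_\tau(L)$ has rank at least $c-4$.
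\end{prop}

\begin{proof}
We may assume $k=\kb$. Fix a basis $\tau,\tau'$ of $k^2$ and write $\sigma=\tau'+\mu\tau$. Let $Z_j\subset X\times\A^1$ be the reduced locally closed set of those $(L,\mu)$ for which the radical $K$ of $f_\sigma|R_\tau(L)$ has dimension $j$. We shall prove
\begin{equation}\label{dimZ}
\dim Z_j\le\dim X-(j-3).
\end{equation}
For $j\ge5$ this is at most $\dim X-2$. Letting $[\tau]$ vary in $\P^1$ adds at most one to the dimension, and the proposition follows.

Let $(L,\mu)\in Z_j$. For $w\in K$ the linear form $f_\sigma w$ vanishes on $R_\tau(L)$. By \eqref{rankq} there is a unique $x=x(w)\in V$, linear in $w$, with
$$f_\sigma w=f_\tau Lx .$$
Let $(\dot L,\dot\mu)$ be a tangent vector to $Z_j$. The radicals form a vector bundle on $Z_j$, so $w$ has a first order deformation $w+\varepsilon\dot w$ in this bundle. Differentiating $f_\tau(w,LV)=0$ and $f_\sigma(w)=0$ gives
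$$f_\tau(\dot w,Lx)=-f_\tau(w,\dot Lx),\qquad \dot\mu f_\tau(w)+2f_\sigma(w,\dot w)=0 .$$
As $f_\sigma(w,\dot w)=f_\tau(Lx,\dot w)$, the quadratic form
\begin{equation}\label{deriv}
w\longmapsto\dot\mu f_\tau(w)-2f_\tau(w,\dot Lx(w))
\end{equation}
vanishes on $K$. Thus the tangent space to $Z_j$ lies in the kernel of the linear map $T_LX\oplus k\to{\rm Sym}^2K^*$ defined by \eqref{deriv}. We claim that the common zeros of the forms in the image of this map lie in a subspace of dimension at most $2$. The image then has dimension at least $j-2$, and \eqref{dimZ} follows because $X$ is smooth.

Let $w\ne0$ be a common zero, and let $x=x(w)$. Then $f_\tau(w)=0$, and $f_\tau(w,\dot Lx)=0$ for all $\dot L\in T_LX$. Choose a basis $(y_i)$ of $V$ which is orthogonal for both $g_\tau$ and $g_\sigma$. Put $\alpha_i=g_\tau(y_i)$, $\beta_i=g_\sigma(y_i)$ and $x=\sum x_iy_i$. By (N) the points $(\alpha_i:\beta_i)$ of $\P^1$ are distinct. The space $T_LX$ is defined by the vanishing of the symmetric parts of the matrices $f_\tau(Ly_i,\dot Ly_l)$ and $f_\sigma(Ly_i,\dot Ly_l)$. Hence there are symmetric matrices $(s_{il})$ and $(s'_{il})$ such that, for each $l$,
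$$x_l\,f_\tau w=\sum_i\,(s_{il}f_\tau+s'_{il}f_\sigma)Ly_i .$$
Evaluating on $Ly_i$ gives $s_{il}\alpha_i+s'_{il}\beta_i=0$. By symmetry, $s_{il}=s'_{il}=0$ for $i\ne l$. Therefore
$$x_l\,f_\tau w=\gamma_l(\beta_lf_\tau-\alpha_lf_\sigma)Ly_l$$
for some $\gamma_l\in k$. Now evaluate on $w$. Since $f_\sigma(w,Ly_l)=g_\tau(x,y_l)=\alpha_lx_l$, we find $\gamma_l\alpha_l^2x_l=0$.

We have $f_\tau w\ne0$: otherwise $w$ would be a multiple of some $e_i$, and $f_\sigma(w)$ would not be zero. So $x_l\ne0$ implies $\gamma_l\ne0$, hence $\alpha_l=0$. Thus $x\in\ker g_\tau$, and $w$ lies in the inverse image under $f_\sigma$ of $f_\tau L(\ker g_\tau)$. The kernels of $g_\tau$ and $f_\sigma$ have dimension at most $1$. This proves the claim.
\end{proof}

\section{Representation over a local field}\label{local}

From now on $k$ is a number field. In this section $v$ is any place of $k$.

Let $I_v$ be the set of $t\in k_v$ such that $\Delta(t)\ne0$ and $Q_t$ has Witt index at least $n+3$. For $t\in I_v$ and $\Pi\in F(k_v)$, the space $R_t(\Pi)$ has Witt index at least $3$.

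\begin{lem}\label{Iv}
The set $I_v$ is open and not empty. If $v$ is not real, it contains all $t$ with $\Delta(t)\ne0$.
\end{lem}

\begin{proof}
If $v$ is not real, anisotropic forms have rank at most $4$, and $m+n\ge2n+9$. If $v$ is real, the signature of $Q_t$ takes opposite values for $t\gg0$ and $t\ll0$, and it jumps by $\pm2$ at each real root of $\Delta$. So it equals $0$ or $\pm1$ on some interval.
\end{proof}

It follows that, for each $\Pi\in F(k_v)$, the points of $\cQ_\Pi(k_v)$ with $t\in I_v$ are Zariski dense in $\cQ_\Pi$. For an open set $\Omega\subset F(k_v)$, let $N(\Omega)$ be the set of $\Pi\in F(k_v)$ which have a neighbour in $\Omega$ at some $t\in I_v$. This set is open. If $\Omega$ is not empty, neither is $N(\Omega)$, by Lemma \ref{lower} and the symmetry of the neighbour relation.

\begin{lem}\label{automatic}
If $v$ is not real and $X(k_v)\ne\emptyset$, then $X(k_v)$ is not compact.
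\end{lem}

\begin{proof}
Take $L\in X(k_v)$, with graph $\Pi$, and $t\in I_v$. Two quadratic forms in at least $9$ variables over $k_v$ have a common nontrivial zero \cite{De}. Let $w$ be such a zero of $f_t$ and $f'$ on $R_t(L)$. If $\varphi_w=0$, then $x\mapsto Lx+\psi(x)w$ belongs to $X(k_v)$ for every linear form $\psi$. If $\varphi_w\ne0$, then $\Pi_w\in F(k_v)\setminus X(k_v)$, while $X(k_v)$ is dense in $F(k_v)$.
\end{proof}

\begin{prop}\label{noncompact}
Assume that $X(k_v)$ is not compact. Consider the pairs $(L,t)\in X(k_v)\times I_v$ such that $R_t(L)$ contains a plane which is totally isotropic for $f_t$ and hyperbolic for $f'$. They form a nonempty open set.
\end{prop}

\begin{proof}
The set is open because the totally isotropic planes form a smooth family over $X\times\{\Delta\ne0\}$.

Since $F(k_v)$ is compact, it contains a point $\Pi$ with $\rho(\Pi)\ge1$. Passing to successive neighbours by Lemma \ref{lower}, we may assume $\rho(\Pi)=1$. Let $x$ span $\Pi\cap M$, and let $\lambda$ be a linear form with kernel $\Pi+M$.

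For almost all $t$, the forms $Q'x$ and $\lambda$ are linearly independent on $R_t(\Pi)$. Indeed, for almost all $t$ the form $\lambda$ is not zero there, by Lemma \ref{basic}(ii). A dependence then reads $Q'x+b\lambda=Q_ty$ with $y\in\Pi$. Restricting to $M$, we see that the $M$-component of $y$ is $f_t^{-1}f'x$. In the coordinates \eqref{diag} this gives
$$0=Q'(x,y)=\sum_i\frac{x_i^2}{t-a_i},$$
which holds for only finitely many $t$.

Fix $t\in I_v$ for which the two forms are independent. Choose an isotropic $w\in R_t(\Pi)$ such that $\lambda(w)\ne0$, $Q'(x,w)\ne0$, and $Q_tw$, $Q'x$, $\lambda$ are independent on $R_t(\Pi)$. As in the proof of Lemma \ref{lower}, $\Pi_w$ is the graph of some $L\in X(k_v)$.

The space $w^\perp\cap\ker\lambda$ is a complement to $k_vw$ in $w^\perp\subset R_t(\Pi)$. It is thus nondegenerate and isotropic, hence spanned by isotropic vectors. One of them, say $u$, has $Q'(x,u)\ne0$. Since $\lambda(u)=0$, we may represent $u$ by a vector of $M$. Both $x$ and $u$ are orthogonal to $\Pi$ and to $w$ for $Q_t$, so they lie in $R_t(L)$. The form $f_t$ vanishes on their span, while $f'(x)=0$ and $f'(x,u)\ne0$.
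\end{proof}

\section{Rational points}\label{rational}

\begin{prop}\label{WA}
If $\Pi\in F(k)$, then $\cQ_\Pi$ and $F$ satisfy weak approximation.
\end{prop}

\begin{proof}
For $d\ge1$ let $U_d\subset{\rm Sym}^d\cQ_\Pi$ be the open set of cycles whose points have distinct $t$-coordinates. We have $U_1=\cQ_\Pi$. By a theorem of Ji and Suzuki \cite[Theorem 1.3]{JS}, $F$ is $k$-birational to ${\rm Sym}^n\cQ_\Pi$. Weak approximation is a birational invariant of smooth geometrically integral varieties, so it suffices to treat $U_d$.

There is a smooth morphism from $U_d$ to the affine space of monic polynomials $h(t)$ of degree $d$. If $h$ is separable and prime to $\Delta$, the fibre above $h$ is the Weil restriction, from $k[t]/(h)$ to $k$, of the projective quadric attached to a nondegenerate form of rank $c$.

Let points of $U_d(k_v)$ be given for $v$ in a finite set $S$. By Lemma \ref{Iv} we may assume that $S$ contains the real places. Choose $h\in k[t]$ close to their images. The fibre above $h$ then has $k_v$-points close to the given ones. Since $c\ge5$, it has points at all other places too. Smooth quadrics over number fields satisfy the Hasse principle and weak approximation, and this concludes the proof.
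\end{proof}

Let $S$ be a finite set of places containing the archimedean and the dyadic places. Assume that $Q$ and $Q'$ have coefficients in $O_S$, and that the leading coefficient and the discriminant of $\Delta$ are units in $O_S$. For $v\notin S$, subsections \ref{setup} and \ref{neighbours} then apply over $\kappa_v$. The varieties $\cQ^\circ_\Pi$ are the fibres of a morphism of schemes of finite type over $O_S$, and they are geometrically irreducible by Lemma \ref{lower}. By Theorem \ref{lw}, after enlarging $S$ we have
\begin{equation}\label{big}
\cQ_\Pi^\circ(\kappa_v)\ne\emptyset\qquad\text{for all }v\notin S\text{ and all }\Pi\in F(\kappa_v).
\end{equation}
We call such a set $S$ {\it admissible}.

For $v\notin S$ and $\Pi\in F(k_v)$, let $\rho_v(\Pi)$ be the value of $\rho$ on the reduction of $\Pi$. Thus $\rho_v(\Pi)=0$ if and only if $\Pi$ is the graph of a matrix with entries in $O_v$. Lifting a point \eqref{big} by Hensel's lemma, we obtain:
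\begin{equation}\label{lift}
\text{each $\Pi\in F(k_v)$ has a neighbour $\Pi'$ with $\rho_v(\Pi')\le\max(\rho_v(\Pi)-1,0)$.}
\end{equation}

\begin{prop}\label{mild}
Assume $F(k)\ne\emptyset$. Let $S$ be admissible, and for $v\in S$ let $\Omega_v\subset F(k_v)$ be a nonempty open set. There exists $\Pi\in X(k)$ such that $\Pi\in\Omega_v$ for $v\in S$ and $\rho_v(\Pi)\le1$ for $v\notin S$.
\end{prop}

\begin{proof}
We prove the statement with the bound $\rho_v\le j$, for all families $(\Omega_v)$ at once, by descending induction on $j$. For $j=n$ it follows from Proposition \ref{WA}.

Suppose that it holds for some $j\ge2$. We may assume $\Omega_v\subset X(k_v)$. Apply the statement to the sets $N(\Omega_v)$, and let $\Pi\in X(k)$ be the resulting point. The set $T$ of places $v\notin S$ with $\rho_v(\Pi)>0$ is finite. By \eqref{lift} and weak approximation on $\cQ_\Pi$, there is a $k$-rational neighbour $\Pi'$ of $\Pi$ such that $\Pi'\in\Omega_v$ for $v\in S$ and $\rho_v(\Pi')\le j-1$ for $v\in T$.

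Let $v\notin S\cup T$. The reductions of $\Pi$ and $\Pi'$ both contain the reduction of $\Pi\cap\Pi'$, which has dimension $n-1$. As $\rho_v(\Pi)=0$, we get $\rho_v(\Pi')\le1\le j-1$.
\end{proof}

\section{Integral points on certain intersections of two quadrics}\label{aux}

Let $q,\delta$ be quadratic forms on a vector space $U$. We say that $U$ has {\it type $r$} if $q$ is nondegenerate and $\delta+\mu q$ has rank at least $r$ for every $\mu$ in an algebraic closure of the ground field. If $q(w)=0$ and $\delta(w)\ne0$, put
$$U_w=\{u\in U:\ q(w,u)=\delta(w,u)=0\}.$$
This is a complement to the line $[w]$ in the $q$-orthogonal $w^\perp$. If $q$ is nondegenerate, so is its restriction to $U_w$, whose Witt index is one less.

\begin{lem}\label{type}
Let $U$ have type $r\ge2$ and dimension at least $5$, over an algebraically closed field.

{\rm(i)} For a general $q$-isotropic vector $w$, the space $U_w$ has type $\min(r-1,\dim U-3)$.

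{\rm(ii)} There are $u,u'\in U$, spanning a plane on which $q$ vanishes, with $\delta(u)=0$ and $\delta(u,u')\ne0$.
\end{lem}

\begin{proof}
(i) Only finitely many of the forms $\delta+\mu q$ are degenerate. For general $w$ the hyperplane $w^\perp$ contains none of their radicals, so these forms keep their rank on $w^\perp$. The others have rank at least $\dim U-2$ there. Splitting off $w$ lowers each rank by one.

(ii) The Picard group of the projective quadric $q=0$ is generated by a hyperplane section. The divisor $\delta=0$ on it is not twice a hyperplane section, since $r\ge2$. It is therefore reduced, and has a smooth point $[u]$. Then $\delta(u,\cdot)$ does not vanish on $u^\perp$, and $u^\perp$ is spanned by $q$-isotropic vectors.
\end{proof}

\begin{prop}\label{twoquadrics}
Let $c\ge9$. Let $S$ be a finite set of places of $k$ containing the archimedean places, the dyadic places, and all places of norm less than a suitable constant depending only on $c$. Let $v_0\in S$. Let $q,\delta$ be quadratic forms on a projective $O_S$-module $\Lambda$ of rank $c$, and let $U=\Lambda\otimes k$. Assume:

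{\rm(a)} $U$ has type $5$, and $q$ has Witt index at least $3$ over $k$.

{\rm(b)} For $v\notin S$, over $\overline{\kappa}_v$, the form $q$ has rank at least $c-1$ and each $\delta+\mu q$ has rank at least $5$.

{\rm(c)} $U\otimes k_{v_0}$ contains a plane which is totally isotropic for $q$ and hyperbolic for $\delta$.

Let $Y\subset U$ be defined by $q=0$, $\delta=1$. Then $Y(k)\cap\Lambda$ is dense in $\prod_{v\in S\setminus\{v_0\}}Y(k_v)$.
\end{prop}

\begin{proof}
Write $\Lambda_v=\Lambda\otimes O_v$. At a point $w$ with $q(w)=0$ and $\delta(w)=1$ which is not in the radical of $q$, the forms $q(w,\cdot)$ and $\delta(w,\cdot)$ are independent. In particular $Y$ is smooth. Let points of $Y(k_v)$, for $v\in S\setminus\{v_0\}$, be given.

\smallskip
{\it Step 1. For $v\notin S$, every hyperplane of $U\otimes k_v$ meets $Y(k_v)\cap\Lambda_v$.}

Intersect the hyperplane with $\Lambda_v$ and reduce modulo $v$. On the resulting space $H$, the form $q$ has rank at least $6$ and each $\delta+\mu q$ has rank at least $3$. The graded ring $\overline\kappa_v[H]/(q)$ is normal, and $\delta$ is not the square of a linear form in it. So $\delta$ is not a square in its field of fractions. The variety $q=0$, $\delta=1$ in $H$, which is the double cover of an open subset of the projective quadric defined by $\sqrt\delta$, is thus geometrically irreducible. By Theorem \ref{lw} it has a $\kappa_v$-point outside the radical of $q|H$. This point is smooth, and it lifts by Hensel's lemma.

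\smallskip
{\it Step 2. Choice of a rational point.}

For the same reason, the variety $q=0$, $\delta=z^2$ in $\P^c$ is geometrically integral. It is not a cone, since its pencil contains a nondegenerate form. The variety $Y$ has points over all completions, by Step 1 and (c). The points of $Y(k_{v_0})$ which lie in a plane as in (c) form a nonempty open set. By Theorem \ref{ctssd} and Lemma \ref{type}(i), there exists $w_0\in Y(k)$ which lies in this open set, is as close as we wish to the given points, and is such that $U_0=U_{w_0}$ has type $4$. Let $T$ be the finite set of places $v\notin S$ with $w_0\notin\Lambda_v$.

\smallskip
{\it Step 3. Choice of an affine quadric through $w_0$.}

Let $B$ be the variety of planes $P\subset U_0$ on which $q$ vanishes. It is a projective homogeneous space of $SO(q|U_0)$ with a $k$-point. Hence it is $k$-rational and satisfies weak approximation. For $P\in B$ put $W=[w_0]\oplus P$. The form $q$ vanishes on $W$, and the sum is orthogonal for $\delta$. We choose $P\in B(k)$ and a place $v_1\notin S\cup T$ with the following properties.

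\begin{enumerate}
\item[(i)] $\delta|P$ is nondegenerate.
\item[(ii)] $\delta|P$ represents $-1$ over $k_{v_0}$.
\item[(iii)] For $v\in T$, the space $W\otimes k_v$ contains a point $w_v$ of $Y(k_v)\cap\Lambda_v$.
\item[(iv)] $P\otimes k_{v_1}$ has a $\delta$-orthogonal basis $p,p'$ such that $p\in\Lambda_{v_1}$, $\delta(p)$ is a unit, and $\delta(p')$ has odd valuation.
\end{enumerate}

Condition (i) defines a dense Zariski open subset of $B$, by Lemma \ref{type}(ii). The other conditions are open in $B(k_v)$ at the places concerned. So it is enough to satisfy each of them locally. Note that every $q$-isotropic vector of $U_0\otimes k_v$ lies in some $P\in B(k_v)$.

For (ii), intersect $U_0\otimes k_{v_0}$ with a plane as in (c) through $w_0$. For (iii), use Step 1 to choose $w_v\in w_0^\perp$, and let $P$ contain its component in $U_0\otimes k_v$. For (iv), choose over a finite extension $k'$ of $k$ a general $q$-isotropic vector $p$ of $U_0$. The space $(U_0)_p$ has type $3$ and dimension at least $5$. After enlarging $k'$, it contains vectors $u,u'$ as in Lemma \ref{type}(ii). Take $v_1$ such that $k'$ embeds in $k_{v_1}$, $p$ is integral and $\delta(p)$ is a unit. Take $p'=u+\epsilon u'$. Then $\delta(p')=2\epsilon\delta(u,u')+\epsilon^2\delta(u')$ has odd valuation for a suitable small $\epsilon$.

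\smallskip
{\it Step 4. The Brauer--Manin condition on the quadric.}

Let $Z\subset W$ be the quadric $\delta=1$. It is contained in $Y$. The form $\delta|W$ is nondegenerate by (i), and isotropic over $k_{v_0}$ by (ii). By (iv), $d=-{\rm disc}(\delta|W)$ has odd valuation at $v_1$.

For $v\in T$, Witt's theorem gives $\gamma_v\in SO(\delta|W)(k_v)$ with $\gamma_vw_0=w_v$. For $v\notin T\cup\{v_1\}$ put $\gamma_v=1$. At $v_1$, choose $y\in O_{v_1}w_0+O_{v_1}p$ such that $\delta(y)$ is a nonsquare unit. Let $\gamma$ be the product of the reflections of $\delta|W$ in $y$ and in $w_0$. Then $\gamma w_0\in\Lambda_{v_1}$ and
$$(d,\theta(\gamma))_{v_1}=(d,\delta(y))_{v_1}=-1 .$$
So one of the choices $\gamma_{v_1}=1$, $\gamma_{v_1}=\gamma$ gives $\prod_v(d,\theta(\gamma_v))_v=1$. By Theorem \ref{ctx} there is a point of $Z(k)$ which is close to $w_0$ for $v\in S\setminus\{v_0\}$ and lies in $\Lambda_v$ for all $v\notin S$.
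\end{proof}

\section{Representation of a pair by a pair over a ring of integers}\label{integers}

\begin{thm}\label{main}
Let $k$ be a number field. Let $f,f'$ be quadratic forms in $m$ variables and $g,g'$ quadratic forms in $n$ variables over $k$, satisfying {\rm(N)}, with
$$m\ge n+9.$$
Let $X$ be the variety of linear maps $L$ such that $f\circ L=g$ and $f'\circ L=g'$. Assume $X(k)\ne\emptyset$. Let $v_0$ be a place of $k$. If $v_0$ is real, assume that $X(k_{v_0})$ is not compact. Then $X$ satisfies strong approximation off $v_0$.
\end{thm}

\begin{proof}
By Lemma \ref{automatic}, $X(k_{v_0})$ is noncompact in all cases. Let $S$ be an admissible set containing $v_0$. For $v\in S\setminus\{v_0\}$ let $\mathcal U_v\subset X(k_v)$ be a nonempty open set. We must find a point of $X(k)$ which lies in each $\mathcal U_v$ and has entries in $O_S$. It will be of the form \eqref{reflect}.

\smallskip
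{\it Choice of $L$.} For $v\in S\setminus\{v_0\}$ let $\Omega_v=N(\mathcal U_v)\cap X^\circ(k_v)$. Let $\Omega_{v_0}$ be the intersection of $X^\circ(k_{v_0})$ with the projection of the open set of Proposition \ref{noncompact}. These sets are open and not empty. Proposition \ref{mild} gives $L\in X^\circ(k)$ with $L\in\Omega_v$ for $v\in S$ and $\rho_v(L)\le1$ for $v\notin S$. Fix $t_{v_0}\in I_{v_0}$ such that $(L,t_{v_0})$ is as in Proposition \ref{noncompact}.

Choose a finite set $S_1\supset S$ which contains the places of small norm required in Proposition \ref{twoquadrics}, and such that for $v\notin S_1$ the matrix $L$ is integral and its reduction satisfies the conclusion of Proposition \ref{rank} over $\overline\kappa_v$. This is possible: the pairs $(\tau,\sigma)$ for which that conclusion fails form a constructible subset of $GL_2$ over a ring of $S'$-integers, and its generic fibre is empty.

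For each $v\in S_1\setminus\{v_0\}$ the point $L$ has a neighbour, at some $t_v\in I_v$, which lies in $\mathcal U_v$ if $v\in S$, and which is an integral matrix if $v\notin S$. In the second case this follows from \eqref{lift} and $\rho_v(L)\le1$. By \S\ref{neighbours} this neighbour is $L_{w_v}$ for some $w_v\in R_{t_v}(L)$ with $f_{t_v}(w_v)=0$ and $f'(w_v)\ne0$. Put
$$\tau_v=(f'(w_v),-f(w_v))=f'(w_v)\cdot(1,t_v).$$

\smallskip
{\it Choice of a basis of the pencil.} There is a matrix in $SL_2(O_{S_1})$, with rows $\tau$ and $\sigma$, such that $\tau$ is as close as we wish to $\tau_v$ for $v\in S_1\setminus\{v_0\}$, and $\tau_1/\tau_0$ is as close as we wish to $t_{v_0}$ at $v_0$.

Indeed, strong approximation for $SL_2$ off $v_0$ gives a matrix satisfying the first condition. Choose $t\in k$ close to $t_{v_0}$, with $\tau_1-t\tau_0\ne0$. Apply to both rows the transvection
$$(x_0,x_1)\longmapsto(x_0,x_1)+b\,(x_1-tx_0)\,(1,t).$$
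Here $b\in k^*$ is very small at the places of $S_1\setminus\{v_0\}$, and $b$, $bt$, $bt^2$ lie in $O_{S_1}$. The first condition is preserved. By the product formula $b$ is very large at $v_0$, which gives the second.

\smallskip
{\it Choice of $w$.} Consider
$$Y_\tau=\{w\in R_\tau(L):\ (f'(w),-f(w))=\tau\}.$$
As $\tau_0\sigma_1-\tau_1\sigma_0=1$, this variety is defined in $R_\tau(L)$ by $f_\tau=0$, $f_\sigma=1$. The $Y_\tau$ therefore form a smooth family over the open set $\det Q_\tau\ne0$ of $\A^2$. Since $w_v\in Y_{\tau_v}(k_v)$, we may assume that $Y_\tau(k_v)$ has a point close to $w_v$ for each $v\in S_1\setminus\{v_0\}$.

Let $\Lambda=R_\tau(L)\cap O_{S_1}^m$, and let $q,\delta$ be the restrictions of $f_\tau,f_\sigma$ to $\Lambda$. By \eqref{rankq} over the residue fields, $\Lambda$ is the kernel of a surjection $O_{S_1}^m\to O_{S_1}^n$, so its formation commutes with reduction. We check the hypotheses of Proposition \ref{twoquadrics} for the set $S_1$.

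The conditions on ranks in (a) and (b) follow from \eqref{rankq}, the choice of $L$ and $S_1$, and the inequality $c-4\ge5$. We have $\tau_1/\tau_0\in I_v$ at all real places, hence at all places by Lemma \ref{Iv}. So $q$ has Witt index at least $3$ over $k$. On a plane where $f_\tau$ vanishes we have $f_\sigma=f'/\tau_0$, so (c) follows from the openness in Proposition \ref{noncompact}.

We thus obtain $w\in Y_\tau(k)\cap O_{S_1}^m$, close to $w_v$ for $v\in S_1\setminus\{v_0\}$. The point $L_w\in X(k)$ is close to $L_{w_v}$ at these places. It therefore lies in $\mathcal U_v$ for $v\in S\setminus\{v_0\}$, and it is integral at $v\in S_1\setminus S$. Finally, $f_\tau(w,Lx)=0$ and $f'(w)=\tau_0$ give $f'(w,Lx)/f'(w)=f_\sigma(w,Lx)$. Hence
$$L_w(x)=Lx-2f_\sigma(w,Lx)\,w,$$
and this is integral at all $v\notin S_1$.
\end{proof}

For an $O$-scheme ${\bf X}$ with generic fibre $X$ and an archimedean place $v$, put ${\bf X}(O_v)=X(k_v)$. In the next statement the model is arbitrary, so that one may prescribe congruence conditions on $L$, or ask that $L$ be primitive.

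\begin{cor}\label{criterion}
Assume {\rm(N)} and $m\ge n+9$. Let ${\bf X}$ be a separated $O$-scheme of finite type with generic fibre $X$. Assume that $k$ has a complex place, or a real place $v$ such that $X(k_v)$ is not compact. The following conditions are equivalent.

{\rm(i)} ${\bf X}(O)\ne\emptyset$.

{\rm(ii)} $\prod_v{\bf X}(O_v)\ne\emptyset$, and the single form $f+tf'$ represents $g+tg'$ over the field $k(t)$.

{\rm(iii)} ${\bf X}(O)$ is Zariski dense in $X$.
\end{cor}

\begin{proof}
Only (ii) $\Rightarrow$ (iii) needs a proof. Under (ii), the form $Q+tQ'$ has Witt index at least $n$ over $k(t)$. By Amer's theorem \cite{Am}, $Q$ and $Q'$ then vanish on a common $n$-dimensional subspace over $k$. So $F(k)\ne\emptyset$, and $X(k)\ne\emptyset$ by Proposition \ref{WA}. Apply Theorem \ref{main} with $v_0$ archimedean. It shows that ${\bf X}(O)$ is dense in ${\bf X}(O_v)$ for each finite $v$, and ${\bf X}(O_v)$ is a nonempty open subset of $X(k_v)$.
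\end{proof}

\begin{cor}\label{imaginary}
Keep the assumptions of Corollary \ref{criterion}. Assume moreover that $n\le2$, or that $k$ is totally imaginary and $m\ge2n+6$. If $\prod_v{\bf X}(O_v)\ne\emptyset$, then ${\bf X}(O)\ne\emptyset$.
\end{cor}

\begin{proof}
By the previous proof it is enough to show that $F(k)\ne\emptyset$. For $n=1$ use Theorem \ref{ctssd}. For $n=2$ use the Hasse principle for lines on smooth intersections of two quadrics in at least $11$ variables \cite[Proposition 2.11]{BCR}.

Over a totally imaginary field, two quadratic forms in at least $9$ variables have a common nontrivial zero \cite[\S10]{CTSSD}. Suppose that $Q$ and $Q'$ vanish on a subspace of dimension $j\le n-1$. Its orthogonal for both forms, taken modulo the subspace itself, has dimension at least $m+n-3j\ge9$. So the subspace can be enlarged.
\end{proof}

\begin{rem}
Here is a sufficient condition for noncompactness at a real place. Suppose that the signatures of $f_t$ and $g_t$ differ by less than $m-n$ for all real $t$ with $\Delta(t)\ne0$. By Witt's theorem on forms over $\R(t)$ \cite{Wi}, the form $Q+tQ'$ has Witt index at least $n+1$ over $\R(t)$. By Amer's theorem, $Q$ and $Q'$ vanish on a real subspace of dimension $n+1$. Such a subspace meets $M$, so $F(\R)\ne X(\R)$, and $X(\R)$ is nonempty and not compact.
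\end{rem}

\section{Earlier literature; small codimension}\label{earlier}

\subsection{}
For $n=1$ the variety $X$ is an affine intersection of two quadrics, and many tools are available. The circle method applies (Birch \cite{Bi}), and Heath-Brown and Pierce \cite{HBP} treat almost all right hand sides as soon as $m\ge5$. Strong approximation for intersections of two quadrics is also studied in \cite{WXZ}. The interest of Theorem \ref{main} lies in large values of $n$. For the representation of systems of forms by systems of forms, the circle method (Brandes \cite{Br}) requires a number of variables $m$ which grows quadratically with $n$.

\subsection{}
The geometry of $F$ goes back to Reid \cite{Reid}, and the description by symmetric powers used in Proposition \ref{WA} is due to Ji and Suzuki \cite{JS}. For $n=2$, weak approximation on $F$ is proved in \cite{BCR}.

The spaces $R_t(\Pi)$ form the hyperbolic reduction of the pencil along $\Pi$. Passing to a neighbour amounts to a Hecke transformation of this quadratic bundle, as studied for orthogonal bundles in \cite{BG}. The arithmetic prototype is Kneser's construction \cite{Kn}.

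Proving strong approximation by cutting a variety into affine quadrics, and removing their Brauer--Manin obstruction at an auxiliary place, is the approach of \cite{CTX2} and \cite{CTH}. Section \ref{aux} follows that pattern.

\subsection{}
Let us drop the assumption $c\geq9$. The variety $F$ is the zero locus of a section of two copies of ${\rm Sym}^2\Pi^*$ on the Grassmannian. Its anticanonical class is therefore $(c-2)H$, where $H$ is the Pl\"ucker class. The boundary $D=F\setminus X$ is a hyperplane section, so that
$$-(K_F+D)=(c-3)H .$$
For $c=2$ the variety $F$ is geometrically an abelian variety \cite{Reid}. Any model of $X$ then has only finitely many $S$-integral points \cite{Fa}, and strong approximation fails. For $c=3$ the class $K_F+D$ is trivial. For $c\ge4$ the class $-(K_F+D)$ is ample, and it is natural to ask whether Theorem \ref{main} holds in this whole range, at any place $v_0$ where $X(k_{v_0})$ is not compact. The present proof uses $c\ge9$ to find totally isotropic subspaces of dimension $3$ in $R_\tau(L)$, to apply Theorem \ref{ctssd}, and to get the ranks needed in Proposition \ref{twoquadrics}.

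\end{document}
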